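\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Env}{\operatorname{Env}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Link groups and automatic 3-manifold groups are biautomatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a compact orientable 3-manifold is biautomatic if and only if the manifold has no closed Nil or Sol summand, that is, if and only if the group is automatic. In fact, we determine which of these groups act geometrically on a Helly graph: the only further obstruction is a flat summand with holonomy of order six. The main new case is that of graph manifolds, including those with no non-positively curved metric. The method also applies to orbifolds. It shows that all link groups are biautomatic, as are the $n$-enveloping groups of fundamental $n$-quandles of links with no Euclidean, Nil or Sol factor. The word problem in the corresponding quandles is therefore solvable in quadratic time. We also construct finite complete rewriting systems for closed graph manifold groups, which settles the remaining case of a question of Hermiller and Shapiro.
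\end{abstract}

\maketitle

\section{Introduction}
An automatic structure on a group is a regular language of normal forms in which right multiplication by a generator can be checked by a finite automaton. The structure is biautomatic if the same is true of left multiplication. Automatic groups have word problem solvable in quadratic time \cite{ECHLPT}. Biautomatic groups have, in addition, solvable conjugacy problem and rational centralisers \cite{GS}. The theory was developed largely with 3-manifolds in view. Throughout this paper, 3-manifolds are compact, connected and orientable, and boundary spheres are capped off. Epstein, Cannon, Holt, Levy, Paterson and Thurston \cite[Chapter 12]{ECHLPT} proved that, given geometrisation, a 3-manifold group is automatic precisely when the manifold has no closed Nil or Sol summand. The purpose of this paper is to prove the same statement for biautomaticity.

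We were led to this question by quandles. Bardakov, Singh and Singh \cite{BSS} showed that the fundamental quandle $Q(L)$ of an oriented link $L$ is residually finite, and Dhanwani, Saraf and Singh \cite{DSS} did the same for the fundamental $n$-quandle $Q_n(L)$, using the cyclic branched covers of $L$. It follows that these quandles have solvable word problem. However, the resulting algorithm searches through finite quotients, and it provides neither normal forms nor a bound on the running time. To obtain these, one needs finer information about link groups and about the groups of the orbifolds branched over links.

Biautomaticity is known for several classes of 3-manifold groups. Geometrically finite hyperbolic manifolds are treated in \cite[Chapter 11]{ECHLPT}, and Seifert manifolds with hyperbolic base by Neumann and Reeves \cite{NR1}, who extended unpublished work of Gersten. Rebbechi \cite{Reb} proved a combination theorem for relatively hyperbolic groups. The difficulty therefore lies in graph manifolds, where Seifert pieces are glued to each other. Groups acting geometrically on CAT(0) cube complexes are biautomatic \cite{NiR}, but Hagen and Przytycki \cite{HP} showed that a graph manifold group virtually acts in this way only when the manifold is chargeless. More recently, Hagen, Russell, Sisto and Spriano \cite{HRSS} proved that non-geometric graph manifold groups are hierarchically hyperbolic, and hence semihyperbolic by work of Haettel, Hoda and Petyt \cite{HHP}. This does not settle the question, since Hughes and Valiunas \cite{HV} found a hierarchically hyperbolic group that is not biautomatic. Neither does the linearity of graph manifold groups, proved recently by Wise \cite{Wise} and by Wu and Ye \cite{WY}. To our knowledge, the general case has remained open.

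Our results go in two directions. Firstly, we prove that non-geometric graph manifold groups act geometrically on Helly graphs (Theorem \ref{graph helly}). By a theorem of Chalopin, Chepoi, Genevois, Hirai and Osajda \cite{CCGHO}, they are then biautomatic. We deduce that a 3-manifold group is biautomatic if and only if it is automatic, and we determine exactly which 3-manifold groups are Helly (Theorem \ref{main}). Biautomaticity is not known to pass to finite extensions, so the proof never uses a finite cover. For this reason it applies equally to the orbifold groups $\Env_n(Q_n(L))$ (Theorem \ref{links}), and it gives a quadratic solution of the word problem in the associated quandles (Corollary \ref{quadratic}).

The proof starts from an idea of Kapovich and Leeb \cite{KL}, who compared an arbitrary graph manifold with one whose gluing maps exchange fibre and base. Their comparison has a multiplicative error. We build a cubical model for each edge of the Bass--Serre tree, and show that any two models differ by a bounded \emph{additive} error. The group preserves none of the models, but it preserves an integer valued metric close to all of them. We then show that the Helly hull of this metric is locally finite and cocompact. The transport of fibres used in the models is a finite-state version of the quasimorphisms of \cite{HRSS}, and the local finiteness argument is modelled on Lang's use of cone types \cite{Lang}.

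Secondly, we consider finite complete rewriting systems. Hermiller and Shapiro \cite{HS} constructed them for many closed 3-manifold groups and asked about the general case. Gray and Linton \cite{GL} recently answered this question except for closed graph manifolds that do not virtually fibre. We treat all closed graph manifolds, so that every 3-manifold group has such a system (Theorem \ref{fcrs}).

\section{Preliminaries}
We collect here the definitions and the known results that we need.

\subsection{Quandles and their enveloping groups}
A \emph{quandle} is a set with an idempotent binary operation $*$ whose right multiplications are automorphisms. It is an \emph{$n$-quandle} if these automorphisms have order dividing $n$. For an oriented link $L\subset\mathbb S^3$, the quandle $Q(L)$ is generated by the arcs of a diagram, with one relation for each crossing, and $Q_n(L)$ is its largest quotient that is an $n$-quandle. In the notation of \cite{DSS}, the enveloping group $\Env(Q(L))$ is the link group $\pi_1(\mathbb S^3\setminus L)$. The $n$-enveloping group $\Env_n(Q_n(L))$ is its quotient by the $n$-th powers of the meridians. Thus
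$$\Env_n(Q_n(L))\cong\pi_1(\cO(L,n)),$$
where $\cO(L,n)$ is the orbifold with underlying space $\mathbb S^3$ and cone angle $2\pi/n$ along $L$.

Each of these groups $G$ acts on the right on the corresponding quandle, with one orbit for each component of $L$. The $i$-th orbit is the coset space $P_i\backslash G$, where $P_i$ is the abelian subgroup generated by a meridian and a longitude of the $i$-th component \cite{Joyce,HoS}.

\subsection{Biautomatic groups and Helly groups}
A group $G$ with a finite symmetric generating set $S$ is \emph{biautomatic} if there are a regular language over $S$ mapping onto $G$ and a constant $k$ with the following property. If two paths in the Cayley graph are labelled by words of the language, start at distance at most one and end at distance at most one, then they are at distance at most $k$ at all times.

A connected graph is \emph{Helly} if every family of pairwise intersecting balls has a common vertex. A group is \emph{Helly} if it acts on a locally finite Helly graph with finite vertex stabilisers and finitely many orbits of vertices.

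\begin{theorem}\label{known}
The following assertions hold.
\begin{enumerate}
\item Helly groups are biautomatic, and word hyperbolic groups are Helly \cite{CCGHO}.
\item A finitely generated group that is hyperbolic relative to finitely many subgroups is Helly if and only if each of these subgroups is Helly \cite{OV}. This applies, in particular, to the factors of an amalgam over a finite group.
\item A crystallographic group of dimension $k$ is Helly if and only if its point group is conjugate in $\mathrm{GL}_k(\RR)$ to a group of signed permutation matrices \cite{Hoda}.
\item Let $(X,d)$ be a metric space with integer distances. Let $H(X)$ be the set of functions $f:X\to\ZZ$ such that
$$f(y)=\max_{y'\in X}\big(d(y,y')-f(y')\big)\quad\text{for all }y\in X.$$
Joining two functions when their supremum distance is one makes $H(X)$ a Helly graph \cite[Section 4]{CCGHO}.
\end{enumerate}
\end{theorem}

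\section{A criterion for the Helly property}
For points $x,y,y'$ of a metric space $(X,d)$, we write
$$\langle y,y'\rangle_x=d(x,y)+d(x,y')-d(y,y').$$
A \emph{labelling} of $X$ is a map from $X$ to a finite set.

\begin{definition}
The space $X$ is \emph{coarsely hyperconvex} if there is $\delta\ge0$ with the following property. Given finitely many points $x_i$ and numbers $r_i\ge0$ with $d(x_i,x_j)\le r_i+r_j$ for all $i,j$, some $x\in X$ satisfies $d(x,x_i)\le r_i+\delta$ for all $i$.

The space $X$ has \emph{finite type} if, for each $x\in X$ and each integer $R\ge1$, there is a labelling of $X$ such that $\min\{\langle y,y'\rangle_x,R\}$ depends only on the labels of $y$ and $y'$.
\end{definition}

A \emph{rough isometry} is a map that changes distances by a bounded additive amount and has coarsely dense image. Coarse hyperconvexity is clearly invariant under rough isometries. Finite type depends on the exact values of the metric.

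\begin{prop}\label{criterion}
Let $X$ be a coarsely hyperconvex metric space of finite type, with integer distances and finite balls. If $G$ acts on $X$ by isometries, with finite stabilisers and finitely many orbits, then $G$ is Helly.
\end{prop}

\begin{proof}
The group $G$ acts on the Helly graph $H(X)$. Each $f\in H(X)$ is 1-Lipschitz and satisfies $f(y)+f(y')\ge d(y,y')$. Hence $|f(y)-d(x,y)|\le f(x)$ for all $x,y\in X$.

We claim that the set $H_{x,k}=\{f\in H(X)\mid f(x)\le k\}$ is finite for each $x\in X$ and each integer $k\ge0$. For $f\in H_{x,k}$, put $\varepsilon(y)=f(y)-d(x,y)$. Then $|\varepsilon|\le k$ and
$$\varepsilon(y)=\max_{y'\in X}\big(-\langle y,y'\rangle_x-\varepsilon(y')\big).$$
A term with $\langle y,y'\rangle_x\ge2k+1$ is less than $-k$, and it remains so if we replace $\langle y,y'\rangle_x$ by $2k+1$. This replacement therefore does not affect the maximum. It follows that $\varepsilon(y)$ depends only on the label of $y$, for the labelling associated with $x$ and $R=2k+1$. There are finitely many such functions $\varepsilon$, and the claim follows.

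The neighbours of $f$ lie in $H_{x,f(x)+1}$, so $H(X)$ is locally finite. By coarse hyperconvexity and finiteness of balls, for each $f$ there is $x\in X$ with $d(x,y)\le f(y)+\delta$ for all $y$. This says that $f(x)\le\delta$. By the claim, $G$ has finitely many orbits on $H(X)$. Finally, the stabiliser of $f$ preserves the non-empty set $\{x\mid f(x)\le\delta\}$. This set has diameter at most $2\delta$ and is thus finite, so the stabiliser is finite.
\end{proof}

We call a metric space $(Y,D)$ \emph{$\kappa$-tree-like} if it satisfies the following conditions.
\begin{enumerate}
\item[(i)] For all $p,q,a,b\in Y$, we have
$$D(p,q)+D(a,b)\le\max\{D(p,a)+D(q,b),\,D(p,b)+D(q,a)\}+\kappa.$$
\item[(ii)] If $s,s'\ge0$ and $s+s'=D(a,b)$, then some $p\in Y$ has $D(p,a)\le s+\kappa$ and $D(p,b)\le s'+\kappa$.
\end{enumerate}
Metric trees are $0$-tree-like. Products will always carry the sum of the metrics of their factors.

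\begin{lemma}\label{product}
If $Y$ is $\kappa$-tree-like, then $Y\times\RR$ is coarsely hyperconvex with $\delta=2\kappa$.
\end{lemma}

\begin{proof}
Let the given points be $(y_i,t_i)$, and put $\alpha_i=r_i+t_i$ and $\beta_i=r_i-t_i$. The hypothesis gives $D(y_i,y_j)\le\alpha_i+\beta_j$ for all $i,j$. Choose indices $a,b$, possibly equal, that maximise $D(y_a,y_b)-\alpha_a-\alpha_b$, and call the maximum $2m$. Then $\alpha_i+m\ge0$ for all $i$. By (ii), there is $p$ with $D(p,y_a)\le\alpha_a+m+\kappa$ and $D(p,y_b)\le\alpha_b+m+\kappa$. By (i),
$$D(p,y_i)\le\max\{D(y_i,y_a)-\alpha_a,\ D(y_i,y_b)-\alpha_b\}-m+2\kappa.$$
The maximum on the right is at most $\alpha_i+2m$, and it is also at most $\beta_i$. These two bounds together say that $D(p,y_i)+|t_i+m|\le r_i+2\kappa$. Thus $(p,-m)$ is the required point.
\end{proof}

\section{The Helly property for Seifert and graph manifold groups}

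\subsection{Cyclic extensions of hyperbolic groups}
We begin with a single Seifert piece. The optimal paths in the next proof are those used by Neumann and Reeves \cite{NR2} for central extensions. Certain central extensions of surface groups are Garside groups by work of Haettel and Huang \cite{HH}, and so were already known to be Helly.

\begin{prop}\label{seifert}
Let $G$ be a group with an infinite cyclic normal subgroup $\langle z\rangle$ such that $\Gamma=G/\langle z\rangle$ is word hyperbolic. Then $G$ is Helly.
\end{prop}

\begin{proof}
Fix a finite generating set of $G$. Let $d_G$ and $d_\Gamma$ be the resulting left-invariant word metrics, and write $\bar x$ for the image of $x\in G$ in $\Gamma$. By the linear isoperimetric inequality in $\Gamma$, there is an integer $A\ge1$ such that $|k|\le A\,d_G(x,z^kx)$ for all $x$ and $k$. Hence the minimum
$$\varphi(x,y)=\min_{k\in\ZZ}\big(2A\,d_G(z^kx,y)+k\big)$$
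exists. The function $\varphi$ satisfies the triangle inequality, and
$$\varphi(x,x)=0,\qquad\varphi(z^ix,z^jy)=\varphi(x,y)+j-i.$$
Also, $\varphi(gx,gy)$ equals $\varphi(x,y)$ if $g$ centralises $z$, and equals $\varphi(y,x)$ if $g$ inverts $z$. Write $\varphi=D+\beta$, with $D$ symmetric and $\beta$ antisymmetric, and put
$$d(x,y)=\max\{\varphi(x,y),\varphi(y,x)\}=D(x,y)+|\beta(x,y)|.$$

The function $D$ descends to $\Gamma$, and $D\le2A\,d_\Gamma$. Suppose that the minima $\varphi(x,y)=2An+k$ and $\varphi(y,x)=2An'+k'$ are realised by paths of lengths $n$ and $n'$. Then $|k+k'|\le A(n+n')$, which gives $D\ge A\,d_\Gamma$. It follows that $d$ is a left-invariant metric on $G$ with integer distances and finite balls. We verify the two remaining hypotheses of Proposition \ref{criterion}.

Call a geodesic from $z^kx$ to $y$ \emph{optimal} if $k$ realises $\varphi(x,y)$. Suppose that an optimal path has a subpath of length $n$ whose endpoints are at distance $m$ in $\Gamma$. We can replace this subpath by one of length $m$, translating the preceding part of the path by $z^j$ with $|j|\le A(n+m)$. Optimality gives $2An\le2Am+A(n+m)$, so $n\le3m$. Thus optimal paths project to uniform quasi-geodesics in $\Gamma$.

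If $\bar u$ lies on the projection of an optimal path, then $\varphi(x,y)=\varphi(x,u)+\varphi(u,y)$. By stability of quasi-geodesics, we obtain
\begin{equation}\label{additive}
0\le\varphi(x,u)+\varphi(u,y)-\varphi(x,y)\le C(\rho)
\end{equation}
whenever $\bar u$ is within distance $\rho$ of a geodesic from $\bar x$ to $\bar y$. So $D$ is additive along geodesics of $\Gamma$, up to a bounded error. This gives condition (ii) for $(\Gamma,D)$. Applied to a tree approximating four points of $\Gamma$, it also gives condition (i). Taking $\bar u$ in \eqref{additive} to be a centre of a geodesic triangle, we see that
\begin{equation}\label{cocycle}
\beta(x,y)+\beta(y,y')+\beta(y',x)\quad\text{is uniformly bounded.}
\end{equation}
Therefore $x\mapsto(\bar x,\beta(1,x))$ is a rough isometry from $(G,d)$ to $(\Gamma,D)\times\RR$. By Lemma \ref{product}, $(G,d)$ is coarsely hyperconvex.

Now fix $x$ and $R$. By \eqref{additive} and \eqref{cocycle}, there is $R_1$ such that $\langle y,y'\rangle_x<R$ forces the Gromov product $(\bar y|\bar y')_{\bar x}$ in $(\Gamma,d_\Gamma)$ to be less than $R_1$. Let $\kappa_0$ be a hyperbolicity constant for this Gromov product, and fix an integer $R_2>R_1+2\kappa_0$. Label $y$ by the vertex at distance $R_2$ from $\bar x$ on a chosen geodesic to $\bar y$, or by $\bar y$ if the geodesic is shorter.

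Consider a pair of labels carried by some pair with $\langle y,y'\rangle_x<R$. For other pairs of labels there is nothing to prove. By hyperbolicity, every pair $y,y'$ with these labels has $(\bar y|\bar y')_{\bar x}\le R_1+2\kappa_0$. Hence there is a finite set $U\subset G$, depending only on $x$ and $R$, such that
$$\varphi(y,y')=\min_{u\in U}\big(\varphi(y,u)+\varphi(u,y')\big)$$
for all such pairs, and likewise with $y$ and $y'$ exchanged. Add to the label of $y$ the bounded integers $\varphi(y,u)-\varphi(y,x)$ and $\varphi(u,y)-\varphi(x,y)$, for $u\in U$. The labels then determine the non-negative numbers
$$a=\varphi(y,x)+\varphi(x,y')-\varphi(y,y'),\qquad b=\varphi(y',x)+\varphi(x,y)-\varphi(y',y).$$
Put $h=2\beta(x,y)$, $h'=2\beta(x,y')$ and $h_\pm=\max\{\pm h,0\}$. Direct substitution gives
$$\langle y,y'\rangle_x=\min\{h_++h'_-+a,\ h_-+h'_++b\}.$$
Adding the integers $\min\{h_\pm,R\}$ to the label of $y$ shows that $(G,d)$ has finite type.
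\end{proof}

\subsection{Graph structures}
The following definition records what we use about graph manifolds and graph orbifolds.

\begin{definition}\label{structure}
A \emph{graph structure} on a group $G$ consists of an action of $G$ on a tree $\cT$ and, for each vertex $v$, an infinite cyclic subgroup $Z_v$ of the stabiliser $G_v$. We require the following.
\begin{enumerate}
\item The tree has at least one edge, and there are finitely many orbits of edges. Inversions are allowed.
\item We have $Z_{gv}=gZ_vg^{-1}$ for all $g\in G$.
\item The group $G_v/Z_v$ acts properly by isometries on $\HH^2$, with quotient of finite area. There is a $G_v$-equivariant injection from the set of neighbours of $v$ to the set of parabolic fixed points of this action.
\item If $v$ and $w$ are adjacent, then $Z_v\cap Z_w=1$.
\end{enumerate}
\end{definition}

For the rest of this section, $G$ has a graph structure. Let $v$ and $w$ be adjacent. By (3), $Z_v$ and $Z_w$ lie in $G_v\cap G_w$, which is the stabiliser in $G_v$ of a parabolic fixed point. By (4), a generator of $Z_w$ is parabolic in $G_v/Z_v$. Hence $Z_vZ_w\cong\ZZ^2$ has finite index in the stabiliser of the edge $\{v,w\}$.

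\begin{lemma}\label{spine}
One can assign, $G$-equivariantly, a locally finite tree $T_v$ with positive rational edge lengths to each vertex $v$, and a line $\ell_{v,w}\subset T_v$ to each neighbour $w$ of $v$, so that the following hold.
\begin{enumerate}
\item The group $Z_v$ acts trivially on $T_v$, and $G_v/Z_v$ acts properly and cocompactly.
\item Each edge of $T_v$ lies on at most two of the lines, and the lines of two distinct neighbours share at most one edge.
\item A generator of $Z_w$ translates $\ell_{v,w}$ by distance one.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one vertex $v$ in each orbit. We use the spine of Bowditch and Epstein \cite{BE}. For small $\epsilon>0$, choose an invariant family of disjoint horoballs in $\HH^2$, one at each parabolic fixed point, such that for every neighbour $w$ a generator of $Z_w$ translates the corresponding horocycle by $\epsilon$. Let $T_v$ be the 1-skeleton of the Voronoi decomposition of these horoballs. It is locally finite and cocompact, and it is a deformation retract of $\HH^2$, hence a tree. Let $\ell_{v,w}$ be the boundary of the cell corresponding to $w$. The cells are convex, which gives (2).

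The boundary of a cell projects radially and homeomorphically onto its horocycle. The two projections of an edge have the same length, because the reflection in that edge exchanges the two horoballs. Assign this length, divided by $\epsilon$, to the edge. Then (3) holds. Finally, (3) is a finite system of linear equations with integer coefficients in the lengths of the finitely many orbits of edges. Since it has a positive real solution, it has a positive rational one.
\end{proof}

\subsection{Transport of fibres}
Fix a vertex $v$ and a generator $z$ of $Z_v$. For each neighbour $w$, the element $z$ acts as a unit translation on the line $R_w=\ell_{w,v}\subset T_w$. We regard these lines as copies of the fibre at $v$, and we need to compare them.

A \emph{port} is the midpoint of an edge of $T_v$. The stabiliser $H$ of a port $p$ contains $Z_v$ with finite index. The second cohomology of the finite group $H/Z_v$ with coefficients in $Z_v\otimes\QQ$ vanishes. Hence $H$ acts on a line $R_p=\RR$ by maps $t\mapsto\pm t+b$ with $b\in\QQ$, in such a way that $z$ is a unit translation. We make these choices equivariantly.

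A \emph{site} is a port or a neighbour of $v$. Its \emph{support} $|u|\subset T_v$ is the port itself or the line $\ell_{v,u}$, respectively. Each site $u$ now has a line $R_u$, oriented by $z$, with a distinguished set of rational points. In $R_w$, these are the points at rational distance from the vertices.

A \emph{matching} $R_u\to R_{u'}$ is an isometry that commutes with $z$ and preserves rational points. The matchings from $R_u$ to $R_{u'}$ form an affine line over $\QQ$, so finitely many of them can be averaged. Given matchings $\theta(u,u'):R_u\to R_{u'}$, let $c(u,u',u'')$ be the signed length of the translation
$$\theta(u'',u)\,\theta(u',u'')\,\theta(u,u')$$
of $R_u$. We call it the \emph{holonomy} of the triple.

\begin{lemma}\label{transport}
There is a $G_v$-equivariant family of matchings $\theta(u,u')$, indexed by pairs of sites, with the following properties.
\begin{enumerate}
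\item $\theta(u,u)$ is the identity, and $\theta(u',u)=\theta(u,u')^{-1}$.
\item The holonomy is bounded.
\item If $p$ is a port, and $|u|$ and $|u'|$ lie in different components of $T_v\setminus\{p\}$, then $\theta(u,u')=\theta(p,u')\theta(u,p)$.
\item For every sufficiently divisible $m$, there is an equivariant choice of a coset of $\frac1m\ZZ$ in each $R_u$, containing the vertices when $u$ is a neighbour, such that the matchings preserve these cosets.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a pair of sites \emph{elementary} if it consists of a neighbour and a port on its line, or of the midpoints of two adjacent edges. There are finitely many orbits of elementary pairs. The stabiliser of an unordered elementary pair acts affinely on its matchings through a finite group, so it has a fixed point. We can therefore choose $\theta$ on elementary pairs, equivariantly and subject to (1).

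We make these choices first for the pairs containing a neighbour. If two adjacent edges with midpoints $p,q$ lie on a line $\ell_{v,w}$, then $w$ is unique by Lemma \ref{spine}(2), and we take
\begin{equation}\label{flat}
\theta(p,q)=\theta(w,q)\,\theta(p,w).
\end{equation}

For arbitrary ports $p,q$, define $\theta(p,q)$ by composing the matchings between consecutive ports on the geodesic from $p$ to $q$. Then \eqref{flat} holds for all ports $p,q$ on $\ell_{v,w}$. The median of three ports is either one of them or a vertex. In the first case their holonomy is zero. In the second case it equals the holonomy of three ports around that vertex. So the holonomy of triples of ports is bounded.

For distinct sites $u,u'$, let $P(u,u')$ be the set of ports in $|u|$ that are nearest to $|u'|$ when all edges are given length one. It has one or two elements. Define $\theta(u,u')$ to be the average of the matchings
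\begin{equation}\label{average}
\theta(q,u')\,\theta(p,q)\,\theta(u,p)
\end{equation}
over $p\in P(u,u')$ and $q\in P(u',u)$. This extends the earlier definitions, is equivariant, and satisfies (1).

By \eqref{flat}, replacing $p$ in \eqref{average} by any other port $p'$ of $|u|$ changes the matching by the holonomy of $p,p',q$, up to sign. The same applies to $q$. Thus $\theta(u,u')$ is uniformly close to \eqref{average} for \emph{all} ports $p\in|u|$ and $q\in|u'|$. Choosing one port in each of three sites now proves (2).

In the situation of (3), we have $P(u,u')=P(u,p)$ and $P(u',u)=P(u',p)$, and every geodesic between these sets passes through $p$. This proves (3).

Since there are finitely many orbits of sites and of elementary pairs, (4) holds for the elementary matchings for some $m$. It then holds for their compositions. We average one, two or four of these at a time, so (4) holds in general for every multiple of $4m$.
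\end{proof}

We choose these data for one vertex in each orbit and translate them by $G$. We denote them by $\theta_v$ and $c_v$, where the sign of $c_v$ refers to a chosen generator of $Z_v$. We now multiply all lengths by a common integer $m$ as in (4). The edges of each $T_v$ then have integer lengths, the matchings preserve integer points, and the holonomies are integers. Fix positive integers $C$ and $K$ such that $|c_v|\le C$ and every edge of $T_v$ has length at most $K$, for all $v$.

\subsection{The cubical models}
We view each $T_v$ and each line as a graph on its integer points, and form products as Cartesian products of graphs. Ports continue to refer to the original edges. The \emph{plane} of an edge $e=\{v,w\}$ of $\cT$ is the square grid
$$\Pi_e=\ell_{v,w}\times\ell_{w,v}.$$
Let $X$ be the disjoint union of the vertex sets of the planes. The group $Z_vZ_w$ acts on $\Pi_e$ as a lattice of translations. Hence $G$ acts on $X$ with finite stabilisers and finitely many orbits.

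Fix an edge $r$ of $\cT$, called the \emph{root}. For each vertex $v$, let $v^-$ be its neighbour in the direction of the midpoint of $r$. The \emph{block} of $v$ is
$$B_v=T_v\times\ell_{v^-,v}.$$
For each neighbour $w$ of $v$, we embed $\Pi_{\{v,w\}}$ in $B_v$ by
$$(s,t)\longmapsto\big(s,\ \theta_v(w,v^-)\,t\big),\qquad s\in\ell_{v,w},\quad t\in\ell_{w,v}.$$
Let $W_r$ be the graph obtained from the disjoint union of all planes and blocks by joining each vertex of each plane to its images in the two adjacent blocks. Let $d_r$ be its path metric. The graph $W_r$ is locally finite and contains $X$ as a coarsely dense subset. Each $g\in G$ induces an isomorphism $W_r\to W_{gr}$ extending its action on $X$.

We refer to planes and blocks as \emph{parts}. They correspond to the vertices of the barycentric subdivision of $\cT$. The \emph{chain} between two vertices of $W_r$ consists of the parts along the corresponding geodesic, including the first and the last.

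\begin{lemma}\label{gates}
The following assertions hold in $W_r$.
\begin{enumerate}
\item The subgraph spanned by a chain is isometrically embedded.
\item For each part $Y$ and each vertex $x$, there is a vertex $\pi_Yx\in Y$, called the gate of $x$, with $d_r(x,y)=d_r(x,\pi_Yx)+d_r(\pi_Yx,y)$ for all $y\in Y$.
\item If $Y$ is on the chain between $x$ and $x'$, then
$$d_r(x,x')=d_r(x,\pi_Yx)+d_r(\pi_Yx,\pi_Yx')+d_r(\pi_Yx',x').$$
\item Any three vertices have a median, that is, a vertex lying on a geodesic between each two of them. It can be taken to be the median of their gates in the part common to the three chains.
\end{enumerate}
\end{lemma}

\begin{proof}
Map a plane to an adjacent block by its embedding. Map a block to an adjacent plane by projecting the tree coordinate onto the relevant line and then inverting the embedding. Composing these maps gives a 1-Lipschitz retraction of $W_r$ onto any chain. This proves (1) and defines $\pi_Y$.

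We prove (2) by induction on the length of the chain from $x$ to $Y$. Let $Y'$ be the part preceding $Y$. A path from $x$ to $y\in Y$ meets $Y'$, so $d_r(x,y)=d_r(x,\pi_{Y'}x)+d_r(\pi_{Y'}x,y)$. By (1), the last distance can be computed in $Y'\cup Y$. There the assertion follows from the corresponding property of the projection of a tree onto a line.

In (3), every path from $x$ to $x'$ meets $Y$, so the formula follows from (2). Assertion (4) follows from (3), since a product of two trees has medians.
\end{proof}

The next lemma is the key point of the construction. Changing the root alters the gluing in many blocks, but a given pair of points notices the change in at most one of them.

Let $y\in\Pi_e$ and $y'\in\Pi_{e'}$. A block $B_v$ on their chain lies between two planes $\Pi_{\{v,w\}}$ and $\Pi_{\{v,w'\}}$, the first being on the side of $y$. We call $v$ \emph{exceptional} for $y,y'$ if $v^-\notin\{w,w'\}$. There is at most one exceptional vertex, since it must be the point where the path to the root leaves the chain. There is none if $r=e$ or $r=e'$.

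\begin{lemma}\label{compare}
We have $d_e(y,y')=d_{e'}(y,y')$. Denote this number by $d_0(y,y')$. For any root $r$, the difference $\eta(y,y')=d_0(y,y')-d_r(y,y')$ is zero if there is no exceptional vertex. If $v$ is exceptional, and $(s,t)$ and $(s',t')$ are the gates of $y$ and $y'$ in $B_v$, then
\begin{equation}\label{correction}
\eta(y,y')=|t-t'+c_v(v^-,w,w')|-|t-t'|.
\end{equation}
In particular, $|d_0-d_r|\le C$ on $X\times X$.
\end{lemma}

\begin{proof}
By Lemma \ref{gates}(1), we may work in the chain. Up to isomorphism, a block $B_v$ together with its two planes is determined by the identification $\ell_{w,v}\to\ell_{w',v}$ that it induces. This identification is $\theta_v(v^-,w')\theta_v(w,v^-)$, which equals $\theta_v(w,w')$ unless $v$ is exceptional. Thus all roots for which there is no exceptional vertex give the same distance.

If $v$ is exceptional, then the chains in $W_r$ and $W_e$ differ only in that one of the two planes of $B_v$ is shifted along the second coordinate by $c_v(v^-,w,w')$. Formula \eqref{correction} follows from Lemma \ref{gates}(3) with $Y=B_v$.
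\end{proof}

We define $d(y,y)=0$ and
$$d(y,y')=d_0(y,y')+C\qquad\text{for distinct }y,y'\in X.$$
This function is symmetric, integer valued and $G$-invariant. If $x\in\Pi_r$, then
$$d_0(y,y')\le d_r(y,y')+C\le d_0(y,x)+d_0(x,y')+C.$$
Hence $d$ is a metric. The inclusion of $(X,d)$ in any $W_r$ is a rough isometry, and $d$ has finite balls.

The proof of the next proposition is a coarse version of the gluing arguments for hyperconvex spaces; compare \cite{Miesch}.

\begin{prop}\label{hyperconvex}
The space $(X,d)$ is coarsely hyperconvex.
\end{prop}

\begin{proof}
It suffices to treat $W_r$. Take finitely many vertices $x_i$ and numbers $r_i\ge0$ with $d_r(x_i,x_j)\le r_i+r_j$. For a part $Y$, put
$$\rho_i^Y=r_i-d_r(x_i,\pi_Yx_i),\qquad\Delta_Y(i,j)=d_r(\pi_Yx_i,\pi_Yx_j)-\rho_i^Y-\rho_j^Y,$$
where $i=j$ is allowed. By Lemma \ref{gates}(3), $\Delta_Y(i,j)\le0$ if $Y$ is on the chain between $x_i$ and $x_j$.

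Consider a plane $\Pi=\ell_{v,w}\times\ell_{w,v}$, and write $\pi_\Pi x_i=(a_i,b_i)$. We say that $\Pi$ \emph{points to} $w$ if $\Delta_\Pi(i,j)>2K$ for some $x_i,x_j$ in the component of $W_r\setminus\Pi$ containing $B_w$. We claim that such a pair satisfies $|b_i-b_j|\le K$.

Let $s_i,s_j\in T_w$ be the tree coordinates of the gates in $B_w$. Their projections onto $\ell_{w,v}$ are $b_i$ and $b_j$. If $B_w$ is not on the chain between $x_i$ and $x_j$, then $s_i$ and $s_j$ lie on the line of one neighbour of $w$ other than $v$. The claim then follows from Lemma \ref{spine}(2). If $B_w$ is on the chain and $b_i\ne b_j$, then the geodesic from $s_i$ to $s_j$ passes through $b_i$ and $b_j$. Hence $\Delta_\Pi(i,j)=\Delta_{B_w}(i,j)+2\le2$, contrary to the assumption. This proves the claim.

Suppose that $\Pi$ points to $w$ because of $i,j$, and to $v$ because of $k,l$. Then $|b_i-b_j|\le K$ and $|a_k-a_l|\le K$. Writing $d_{ij}$ for the distance between the gates in $\Pi$, we get
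$$d_{ij}+d_{kl}\le|a_i-a_j|+|b_k-b_l|+2K\le d_{ik}+d_{jl}+4K.$$
It follows that
$$4K<\Delta_\Pi(i,j)+\Delta_\Pi(k,l)\le\Delta_\Pi(i,k)+\Delta_\Pi(j,l)+4K\le4K,$$
which is absurd. So no plane points both ways.

Start at any vertex of $\cT$, and move to a neighbour whenever the intervening plane points to it. This walk never backtracks, and each step leads towards one of the finitely many $x_i$. It therefore stops at some vertex $v$.

We show that $\Delta_{B_v}(i,j)\le2K+2$ for all $i,j$. This is clear if $B_v$ is on the chain between $x_i$ and $x_j$. Otherwise, both points lie in or beyond one plane $\Pi$ adjacent to $B_v$, and $\Delta_{B_v}(i,j)=\Delta_\Pi(i,j)+2$. Since $\Pi$ does not point away from $v$, we have $\Delta_\Pi(i,j)\le2K$, as required.

We can now apply Lemma \ref{product} in $T_v\times\RR$ to the gates of the $x_i$, with radii $\rho_i^{B_v}+K+1$. These radii are non-negative by the case $i=j$. After rounding to an integer point, we obtain a vertex within $r_i+K+2$ of each $x_i$.
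\end{proof}

\begin{prop}\label{finite type}
The space $(X,d)$ has finite type.
\end{prop}

\begin{proof}
Fix $x\in X$ and $R$, and choose the root $r$ so that $x\in\Pi_r$. Let $\Omega$ be the ball of radius $R$ about $x$ in $W_r$, and put $\sigma(y,y')=d_r(x,y)+d_r(x,y')-d_r(y,y')$. If $x,y,y'$ are distinct, then
\begin{equation}\label{product formula}
\langle y,y'\rangle_x=\sigma(y,y')+C-\eta(y,y').
\end{equation}
In all cases, $\langle y,y'\rangle_x\ge\sigma(y,y')$.

Let $I(y)$ be the set of vertices on geodesics from $x$ to $y$ in $W_r$. By the existence of medians, $\sigma(y,y')$ is twice the largest distance from $x$ to a point of $I(y)\cap I(y')$. This intersection contains a geodesic from $x$ to each of its points. Hence the sets $I(y)\cap\Omega$ and $I(y')\cap\Omega$ determine $\min\{\sigma(y,y'),2R\}$. We include $I(y)\cap\Omega$ in the label of $y$, and give each point of $X\cap\Omega$ a label of its own.

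We may now restrict to pairs with $\sigma(y,y')<2R$. Their medians with $x$ lie in $\Omega$, and the labels detect any coincidence among $x,y,y'$. By \eqref{product formula}, it remains to refine the labelling so that it determines $\eta(y,y')$ for these pairs.

Let $V$ be the finite set of vertices $v$ such that $B_v$ meets $\Omega$. For $v\in V$, choose a finite subtree $F_v\subset T_v$, made of original edges, and a bounded interval $J_v$, such that $B_v\cap\Omega\subset F_v\times J_v$. Call a neighbour $w$ of $v$ \emph{near} if $\ell_{v,w}$ meets $F_v$. Let $S_v$ be the finite set of sites consisting of the near neighbours and the ports of the edges with exactly one endpoint in $F_v$. If $w$ is not near, then a unique port $p(w)\in S_v$ separates $\ell_{v,w}$ from $F_v$. If $w$ is near, we put $p(w)=w$.

For each $v\in V$, we record in the label of $y$ whether $y$ lies in or beyond a plane $\Pi_{\{v,w\}}$ with $w\ne v^-$, as seen from $B_v$. If it does, we also record
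\begin{itemize}
\item the site $p(w)$;
\item the integers $c_v(v^-,u,w)\in[-C,C]$, for all $u\in S_v$;
\item the point of the $C$-neighbourhood of $J_v$ nearest to the second coordinate $t$ of $\pi_{B_v}y$.
\end{itemize}
There are finitely many possibilities for these data.

Suppose that $v$ is exceptional for $y,y'$, with neighbours $w,w'$ as in Lemma \ref{compare}. Then $B_v$ lies on all three chains between $x,y,y'$, so it contains their median. Consequently, $v\in V$, the geodesic $[s,s']$ meets $F_v$, and the interval between $t$ and $t'$ meets $J_v$. In particular, $p(w)\ne p(w')$. Conversely, if the labels of $y$ and $y'$ record different sites at some $v\in V$, then $v$ is exceptional. So the labels determine whether there is an exceptional vertex, and which vertex it is.

They also determine $c_v(v^-,w,w')$. If $w$ or $w'$ is near, then this number or its negative is recorded. Otherwise, the port $p=p(w)$ separates the two lines, and Lemma \ref{transport}(3) gives
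$$c_v(v^-,w,w')=c_v(v^-,p,w')-c_v(v^-,p,w).$$
Finally, the right side of \eqref{correction} depends on $t-t'$ only through its truncation to $[-C,C]$. Since the interval between $t$ and $t'$ meets $J_v$, this truncation is unchanged when $t$ and $t'$ are replaced by the recorded points. Thus the labels determine $\eta(y,y')$.
\end{proof}

Propositions \ref{criterion}, \ref{hyperconvex} and \ref{finite type} give the main result of this section.

\begin{theorem}\label{graph helly}
Every group with a graph structure is Helly, and hence biautomatic.
\end{theorem}

\section{Biautomaticity of 3-manifold groups and enveloping groups of links}

\subsection{Fundamental groups of 3-manifolds}
We treat irreducible manifolds and link orbifolds together.

\begin{prop}\label{irreducible}
Let $\cO$ be either an irreducible 3-manifold with empty or incompressible boundary, or an orbifold $\cO(L,n)$ with $L$ prime and non-split. If $\cO$ is not a closed Euclidean, Nil or Sol orbifold, then $\pi_1(\cO)$ is Helly.
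\end{prop}

\begin{proof}
We may assume that $\pi_1(\cO)$ is not word hyperbolic. By the geometrisation of manifolds and orbifolds \cite{AFW,BLP,BMP}, a minimal family of disjoint, two-sided, incompressible Euclidean 2-suborbifolds cuts $\cO$ into Seifert fibred pieces and hyperbolic pieces. The group of a hyperbolic piece is hyperbolic relative to the groups of its Euclidean boundary components.

A sphere in $\mathbb S^3$ transverse to a link meets it in an even number of points. So each of these Euclidean 2-orbifolds is a torus or a sphere with four cone points of order two. Its group is a plane crystallographic group whose point group is a 2-group, and the same holds for the group of an $I$-bundle that it bounds. All these groups are Helly by Theorem \ref{known}(3).

Let $N$ be a component of the union of the Seifert pieces. We claim that $\pi_1(N)$ is Helly. Suppose first that no piece of $N$ has hyperbolic base. Since the closed Euclidean, Nil and Sol cases and the virtually cyclic case are excluded, $N$ is an $I$-bundle as above. Next, if $N$ is a single piece with hyperbolic base and no self-gluing, then Proposition \ref{seifert} applies.

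In the remaining case, consider the Bass--Serre tree of the decomposition of $N$. The pieces with Euclidean base are twisted $I$-bundles. They give vertices of valence two, no two of which are adjacent. Erase these vertices, merging the two edges at each, to obtain a tree $\cT$. For each vertex $v$ of $\cT$, let $Z_v$ be the subgroup generated by the regular fibre. Then $G_v/Z_v$ is the group of the base orbifold, whose interior has a complete hyperbolic structure of finite area. The edges at $v$ correspond to distinct parabolic fixed points. If $Z_v\cap Z_w\ne1$ for adjacent $v$ and $w$, then the fibrations extend across the intervening 2-orbifold or $I$-bundle, contrary to minimality. Thus $\pi_1(N)$ has a graph structure, and the claim follows from Theorem \ref{graph helly}.

If there are no hyperbolic pieces, we are done. Otherwise, split $\pi_1(\cO)$ along those members of the family that adjoin a hyperbolic piece. Each edge group is a cusp group on at least one side. By Dahmani's combination theorem \cite[Theorem 0.1]{Dah} (see also \cite{BW}), $\pi_1(\cO)$ is hyperbolic relative to the groups $\pi_1(N)$ and the cusp groups that adjoin no such $N$. The result follows from Theorem \ref{known}(2).
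\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $M$ be a compact connected orientable 3-manifold.
\begin{enumerate}
\item The group $\pi_1(M)$ is biautomatic if and only if no prime summand of $M$ is a closed Nil or Sol manifold. Equivalently, it is biautomatic if and only if it is automatic.
\item The group $\pi_1(M)$ is Helly if and only if no prime summand of $M$ is a closed Nil manifold, a closed Sol manifold, or the closed flat manifold with holonomy $\ZZ/6$.
\end{enumerate}
\end{theorem}

\begin{proof}
Cutting $M$ along spheres and discs expresses $\pi_1(M)$ as a free product. The factors are infinite cyclic groups, the groups of the closed irreducible summands, and groups of irreducible manifolds with non-empty incompressible boundary. By Proposition \ref{irreducible}, every factor is Helly, except possibly those of closed flat, Nil or Sol summands.

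Finitely generated virtually abelian groups are biautomatic \cite[Chapter 4]{ECHLPT}, and free products of finitely many biautomatic groups are biautomatic \cite{GS2}. Hence $\pi_1(M)$ is biautomatic if there is no closed Nil or Sol summand. If there is one, then $\pi_1(M)$ is not automatic \cite[Chapter 12]{ECHLPT}. This proves (1).

For (2), it remains by Theorem \ref{known}(2) to examine closed orientable flat manifolds. Their holonomy groups are rotation groups isomorphic to $1$, $\ZZ/2$, $\ZZ/3$, $\ZZ/4$, $\ZZ/6$ or $\ZZ/2\times\ZZ/2$. All but $\ZZ/6$ are conjugate into the rotation group of the cube, which has no element of order six. The assertion follows from Theorem \ref{known}(3).
\end{proof}

\subsection{Fundamental quandles and $n$-quandles of links}
Every link is built from unknots and prime non-split links by split unions and connected sums. We call these links its \emph{factors}. We say that the pair $(L,n)$ is \emph{ordinary} if $\cO(L',n)$ is not a Euclidean, Nil or Sol orbifold for any factor $L'$ of $L$. By the crystallographic restriction, a rotation in a cocompact lattice of one of these geometries has order $2$, $3$, $4$ or $6$. So $(L,n)$ is ordinary for every link when $n=5$ or $n\ge7$.

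\begin{theorem}\label{links}
Let $L$ be an oriented link in $\mathbb S^3$. Then the link group $\Env(Q(L))$ is Helly and biautomatic. If $n\ge2$ and $(L,n)$ is ordinary, then so is $\Env_n(Q_n(L))$.
\end{theorem}

\begin{proof}
A link exterior has no closed prime summand, so the first assertion follows from Theorem \ref{main}. The group $\pi_1(\cO(L,n))$ is obtained from the groups of the factors by free products and amalgams over $\ZZ/n$. The unknot contributes a finite group. The second assertion therefore follows from Proposition \ref{irreducible} and Theorem \ref{known}.
\end{proof}

We represent elements of a quandle by left-associated words $x_0*^{\pm1}x_1*^{\pm1}\cdots*^{\pm1}x_k$ in its generators.

\begin{corollary}\label{quadratic}
For each oriented link $L$, the word problem in $Q(L)$ is solvable in quadratic time. The same holds for $Q_n(L)$ whenever $(L,n)$ is ordinary.
\end{corollary}

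\begin{proof}
Let $G$ be the corresponding group. A word in the quandle is converted in linear time into an index $i$ and a word representing a coset $P_ig$. So it suffices to decide membership in $P_i$ in quadratic time.

Fix a biautomatic structure on $G$ with unique normal forms. By \cite{GS}, centralisers of finite sets are rational, and rational subgroups are quasiconvex and finitely generated. Hence the centre $A$ of the centraliser of $P_i$ is a finitely generated rational abelian subgroup, and it contains $P_i$.

Given a word, we compute its normal form in quadratic time. This normal form has linear length, and a finite automaton decides whether it represents an element of $A$. If it does, then by quasiconvexity its prefixes lie in a fixed finite set of cosets of $A$. Schreier rewriting therefore expresses it as a word of linear length in generators of $A$. It remains to evaluate this word in the finitely generated abelian group $A/P_i$.
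\end{proof}

The constants above depend on the link, which suggests the following problem.

\begin{problem}
Bound the size of a biautomatic structure on a link group in terms of the crossing number of the link.
\end{problem}

\section{Rewriting systems for 3-manifold groups}
A \emph{finite complete rewriting system} for a group is a finite monoid presentation, with relations oriented as rules, such that every sequence of applications of the rules terminates and each element has exactly one irreducible representative. For a terminating system, the second condition holds provided that, whenever two left sides overlap, the two resulting words can be rewritten to a common word. A group has such a system if a subgroup of finite index has one \cite{GrS}. In this section we may therefore pass to finite covers.

The two-colouring of the pieces in the next proof comes from Hermiller and Shapiro \cite{HS}. The additional point is to use the neighbouring fibres as generators of each piece, and to place the Euler number in a rule that involves one handle of the base.

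\begin{prop}\label{graph fcrs}
The fundamental group of a closed non-geometric graph manifold has a finite complete rewriting system.
\end{prop}

\begin{proof}
By \cite[Section 2]{KL}, there is a finite cover in which each piece is the product of a circle and an orientable surface of positive genus, and adjacent fibres have intersection number $\pm1$. After a further cover of degree at most two, the underlying graph is bipartite. Colour its vertices black and white.

Let $z_v$ be the fibre of the piece $v$. For each edge $e$ at $v$, let $c_{v,e}$ be the element of this piece that represents the fibre on the other side of $e$. The corresponding boundary curve of the base is $c_{v,e}^{\pm1}$ times a power of $z_v$. Let $A_v$ consist of the $c_{v,e}$ and the standard generators of the handles of the base, and let $a_v,b_v$ be the generators of one handle. The group of the piece has the presentation
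$$\big\langle\,z_v,\ A_v\ \big|\ z_v\text{ is central},\ \ b_v^{-1}a_vb_v=z_v^{k_v}u_va_v\,\big\rangle,$$
where $k_v\in\ZZ$ and $u_v$ is a reduced word in $A_v\setminus\{a_v,b_v\}$.

Choose a maximal tree in the graph. For an edge $e$ of this tree with endpoints $v$ and $w$, replace the letters $c_{v,e}$ and $c_{w,e}$ by $z_w$ and $z_v$, respectively. For each other edge $e$, with black endpoint $v$ and white endpoint $w$, add a generator $t_e$ and the relations $c_{v,e}t_e=t_ez_w$ and $z_vt_e=t_ec_{w,e}$. This presents the fundamental group. We use the following rules on the generators and their inverses, where $\epsilon=\pm1$.
\begin{enumerate}
\item[(R0)] For every letter $y$, the rule $yy^{-1}\to1$.
\item[(R1)] For $x\in A_v^{\pm1}$, the rule $xz_v^\epsilon\to z_v^\epsilon x$ if $v$ is black, and $z_v^\epsilon x\to xz_v^\epsilon$ if $v$ is white.
\item[(R2)] For $t=t_e$, $c=c_{v,e}$ and $\tilde c=c_{w,e}$, with $v$ black and $w$ white, the rules
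$$c^\epsilon t\to tz_w^\epsilon,\qquad z_w^\epsilon t^{-1}\to t^{-1}c^\epsilon,\qquad t\tilde c^{\,\epsilon}\to z_v^\epsilon t,\qquad t^{-1}z_v^\epsilon\to\tilde c^{\,\epsilon}t^{-1}.$$
\item[(R3)] For each vertex, whose subscript we omit, the rules
\begin{align*}
ab&\to bz^kua,&a^{-1}b&\to ba^{-1}u^{-1}z^{-k},\\
ab^{-1}&\to u^{-1}z^{-k}b^{-1}a,&a^{-1}u^{-1}b^{-1}&\to z^kb^{-1}a^{-1}.
\end{align*}
\end{enumerate}
These rules hold in the group and imply its defining relations.

To prove termination, give weight $0$ to the letters representing black fibres, namely $z_v^{\pm1}$ with $v$ black and $c_{w,e}^{\pm1}$ with $w$ white. Give weight $2$ to the letters representing white fibres, and weight $1$ to all other letters. Associate three numbers to a word: the number of pairs in which a letter $a_v^{\pm1}$ precedes a letter $b_w^{\pm1}$, for any $v,w$; the length; and the number of pairs in which a letter precedes one of smaller weight. Rule (R3) decreases the first number, and no rule increases it. Rule (R0) decreases the second. Rules (R1) and (R2) preserve the first two and decrease the third. Hence the system terminates.

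We now examine overlaps. No left side is a proper subword of another, and the overlaps of (R0) with itself are trivial.

Each rule in (R1) or (R2) has the form $xy\to y_1x_1$, and the system then also contains $x^{-1}y_1\to yx_1^{-1}$ and $x_1y^{-1}\to y_1^{-1}x$. These two rules resolve the overlaps $x^{-1}xy$ and $xyy^{-1}$ with (R0).

An overlap of two rules from (R1) and (R2) consists of three letters of weights $2,1,0$. The middle letter is not a handle generator, since such a generator belongs to only one piece. The possible overlaps are thus $c^\epsilon t\tilde c^{\,\epsilon'}$ and $z_w^\epsilon t^{-1}z_v^{\epsilon'}$. Whichever rule is applied first, they rewrite to $z_v^{\epsilon'}tz_w^\epsilon$ and $\tilde c^{\,\epsilon'}t^{-1}c^\epsilon$, respectively.

A left side in (R3) begins with $a^{\pm1}$, ends with $b^{\pm1}$, and contains no other such letters. So it overlaps no rule of (R2) or (R3). It overlaps (R1) only when it is followed by $z^\epsilon$ at a black vertex, or preceded by $z^\epsilon$ at a white vertex. These overlaps are resolved by moving all powers of $z$ to one end.

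There remain eight overlaps of (R3) with (R0). In each, after applying (R3), we move the powers of $z$ to one end and apply (R3) once more. The two powers of $z$ cancel. Omitting them, the computations are
\begin{align*}
a^{-1}(ab)&\to a^{-1}bua\to ba^{-1}u^{-1}ua,\\
(ab)b^{-1}&\to buab^{-1}\to buu^{-1}b^{-1}a,\\
a(a^{-1}b)&\to aba^{-1}u^{-1}\to buaa^{-1}u^{-1},\\
(a^{-1}b)b^{-1}&\to ba^{-1}u^{-1}b^{-1}\to bb^{-1}a^{-1},\\
a^{-1}(ab^{-1})&\to a^{-1}u^{-1}b^{-1}a\to b^{-1}a^{-1}a,\\
(ab^{-1})b&\to u^{-1}b^{-1}ab\to u^{-1}b^{-1}bua,\\
a(a^{-1}u^{-1}b^{-1})&\to ab^{-1}a^{-1}\to u^{-1}b^{-1}aa^{-1},\\
(a^{-1}u^{-1}b^{-1})b&\to b^{-1}a^{-1}b\to b^{-1}ba^{-1}u^{-1}.
\end{align*}
In each line, the first and last words have the same free reduction. Hence the system is complete.
\end{proof}

\begin{theorem}\label{fcrs}
The fundamental group of every compact 3-manifold has a finite complete rewriting system. So does $\Env_n(Q_n(L))$, for every oriented link $L$ and every $n\ge2$.
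\end{theorem}

\begin{proof}
By \cite[Proposition 4.5]{GL}, the first assertion follows once it is known for closed graph manifolds that do not virtually fibre. The geometric ones are treated in \cite{HS}, and the others in Proposition \ref{graph fcrs}. The group $\Env_n(Q_n(L))$ contains the fundamental group of the $n$-fold cyclic branched cover of $L$ with index $n$, so the second assertion follows from the first.
\end{proof}

\end{document}
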